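# A variational formula for the slow-scale limit of the KP equation with soliton networks as initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the KP-II equation with initial data concentrated along a finite network of slowly varying curves. The curves may bend, end and cross, and their cross-sections need not be solitons. We prove that the rescaled logarithm of the $\tau$-function converges for all positive times, and we identify the limit. It is the sum of an integral of the Jost functions of the cross-sections and the value of a variational problem for finitely many paths. For any number of half-solitons meeting at a point we evaluate the limit in closed form. The result contains the line, parabolic and resonant solitons that Han, Kodama, Li and Sun obtained formally for V-shaped data. It also contains a diffracted wave that the modulation equations do not describe.

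## 1. Introduction

We consider the KP equation
$$(4u_t+6uu_x+u_{xxx})_x+3u_{yy}=0. \tag{1.1}$$
For each pair $q<p$ it has the $[q,p]$-soliton
$$u=2\lambda^2\operatorname{sech}^2\lambda\big(x+2cy-(p^2+pq+q^2)t\big),\qquad \lambda=\tfrac{p-q}2,\quad c=\tfrac{p+q}2 .$$

Two half-solitons joined into a V model the Mach reflection of shallow water waves [3]. Kao and Kodama [2] studied this problem numerically. Ryskamp et al. [4, 5] applied modulation theory, and Wang and Hoefer [6] recently extended it to Y- and X-shaped waves. Han, Kodama, Li and Sun [1] classified the V-shaped data by means of a quasi-linear system for $(q,p)$, the $\kappa$-system, in the slow scales
$$(X,Y,T)=\epsilon(x,y,t).$$
Their main result is a pattern of line solitons and parabolic solitons, in which each shock is regularized by adding a soliton. They leave data with more half-solitons for future work.

These descriptions are formal: both the $\kappa$-system and the rule at a shock are assumed to govern (1.1). The rigorous stability results [7, 8, 9] concern small perturbations of exact solitons, and V-shaped data are not of that kind.

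In this paper we find the slow-scale limit of (1.1) itself, for a much larger class of data. Write $u=2(\ln\tau)_{xx}$. Theorem 3.2 states that
$$\epsilon\ln\tau(X/\epsilon,Y/\epsilon,T/\epsilon)\longrightarrow F(X,Y,T)$$
for an arbitrary network of ridges, and it gives $F$ explicitly. There is no smallness assumption and no restriction to times before wave breaking. Theorem 6.1 evaluates $F$ for any number of half-solitons.

As for the contour plots of exact solitons [12], a corner line of $F$ represents a soliton, and the jump of $\nabla F$ gives its mass, slope and speed. Our convergence is at this level. We do not prove convergence of the profile on the unit scale, which is the local stability conjectured in [1, 2], and we do not compute phase shifts.

The starting point is the Airy path integral of Quastel and Rodriguez [10]. In [11] they use it for the zero-dispersion limit, in which the data fill a region of the slow plane and $\ln\tau$ has order $\epsilon^{-2}$. For ridges that limit vanishes, and we compute the term of order $\epsilon^{-1}$. The subharmonicity argument in Section 4 follows an idea of Widom [21] for Toeplitz determinants. The optimal paths in Sections 5 and 6 resemble those of the tangent method [22] and of the upper tail of the directed landscape [23].

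Section 2 collects the results we quote. Section 3 states the formula and reduces its proof to two propositions, which are proved in Sections 4 and 5. Section 6 treats half-solitons and ends with a summary.

## 2. Background

### 2.1. The Airy path integral

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble. For real initial data $u_0$ and $t>0$, put
$$\tau(x,y,t)=\mathbb E\exp\sum_{j}\int_{\mathbb R}u_0\Big(x+\frac{(s-y)^2}{3t}-(3t)^{1/3}\mathcal A_j\big((3t)^{-2/3}s\big),\,s\Big)ds. \tag{2.1}$$

**Theorem 2.1** ([10, Theorem 1.4]). *Let $u_0$ be bounded and measurable. Suppose that, for some $\delta>0$, either $|u_0|\le Ce^{-\delta\max(x,0)}$, or $u_0\in C^5$ and its derivatives of order at most five are bounded by $Ce^{C|y|-\delta x}$. Then $0<\tau<\infty$, and $u=2(\ln\tau)_{xx}$ is a classical solution of (1.1) for $t>0$ that tends to $u_0$ in distributions as $t\downarrow0$.*

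The variables $(\phi,t,x,r)$ of [10] are our $(-u,3t,y,x)$. By "the solution" we always mean this one. See [10] for its uniqueness classes.

### 2.2. The Airy lines

Fix $T>0$ and set
$$\beta=\frac1{3T},\qquad z_j(s)=(\beta\epsilon)^{-1/3}\mathcal A_j\big((\beta\epsilon)^{2/3}s\big),\qquad H=-\partial_z^2+\beta\epsilon z .$$
All Brownian motions have generator $\partial^2$. We use four known facts.

**(A1)** The lines are determinantal [13]. The kernel $K(z,s;z',s')$ is that of $e^{(s-s')H}1_{H<0}$ for $s\ge s'$, and that of $-e^{(s-s')H}1_{H>0}$ for $s<s'$.

**(A2)** Given everything else, $z_1,\dots,z_n$ on an interval are Brownian bridges, weighted by $\exp(-\beta\epsilon\sum_j\int z_j\,ds)$ and conditioned on $z_1>\dots>z_n>z_{n+1}$. This is the Gibbs property [14] after a Cameron–Martin shift.

**(A3)** The lines are the limit in law of the top lines of the stationary Dyson Brownian motion [14, 15]. That process is the ground state process of $N$ fermions with Hamiltonian $H_N=H+c_Nz^2$, where $c_N>0$ is chosen so that the $N$th eigenvalue is zero.

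**(A4)** For each $j$ and large $v$,
$$\mathbb P(\mathcal A_j(0)>v)\le C_je^{-\frac43jv^{3/2}},\qquad \mathbb P(\mathcal A_j(0)<-v)\le e^{-cv^{3/2}\ln v},$$
$$\mathbb P\Big(\max_{0\le s\le1}|\mathcal A_j(s)-\mathcal A_j(0)|>v\Big)\le C_je^{-c_jv^2}.$$
The first bound is [16, Lemma 2.1], and the third follows from [15, 17]. The second is Bennett's inequality: the number of points above $-v$ is a sum of independent Bernoulli variables, with mean of order $v^{3/2}$ and variance $O(\ln v)$ [18].

### 2.3. The spectral data of a cross-section

Let $U$ be real and continuous, with $|U(\xi)|\le C(1+|\xi|)^{-3}$. Write $\bar U=\int U$ and $U^{1/2}=|U|^{1/2}\operatorname{sgn}U$. Let $\lambda_1^2>\lambda_2^2>\cdots$ be the positive eigenvalues of $\partial^2+U$, continued by zeros, and put
$$\Lambda(N;U)=\lambda_1^2+\dots+\lambda_N^2 .$$

The Jost function is
$$a(k;U)=\det\big(1-|U|^{1/2}(k^2-\partial^2)^{-1}U^{1/2}\big),\qquad \operatorname{Re}k>0 .$$
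It extends continuously to $\operatorname{Re}k\ge0$, $k\neq0$, and it has no zero with $\operatorname{Im}k\ne0$. In the first quadrant we take the branch of $\ln a$ that vanishes at infinity. The Hilbert–Schmidt bound for $\det_2$ gives $\ln a+\bar U/2k=O\big(|k|^{-2}(\operatorname{Re}k)^{-1}\big)$ there as $k\to\infty$.

For $\operatorname{Re}\zeta\ge0$ and $\operatorname{Im}\zeta>0$, define
$$\sigma(\zeta;U)=\frac{\bar U}{\pi}\operatorname{Im}\zeta+\frac2\pi\operatorname{Im}\int_\zeta^{\zeta+\infty}\Big(k\ln a(k;U)+\frac{\bar U}2\Big)dk. \tag{2.2}$$

For $U=2\lambda^2\operatorname{sech}^2\lambda\xi$ there is one eigenvalue $\lambda^2$, and $a=(k-\lambda)/(k+\lambda)$. In this case
$$\sigma=\frac1\pi\operatorname{Im}\Big[2\lambda\zeta-(\zeta^2-\lambda^2)\ln\frac{\zeta-\lambda}{\zeta+\lambda}\Big]=\frac{4\lambda}\pi\operatorname{Im}\zeta-\frac2\pi\int_{-\lambda}^{\lambda}\xi\arg(\zeta+\xi)\,d\xi. \tag{2.3}$$
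This expression is positive and is invariant under $\zeta\mapsto-\bar\zeta$.

## 3. The variational formula

### 3.1. The initial value problem

**Definition 3.1.** A *ridge network* is a finite family $(I_r,\gamma_r,U_r)$ with the following properties.

- $I_r$ is a closed interval, possibly unbounded.
- The crest $\gamma_r\in C^1(I_r)$ has bounded derivative, and two different crests agree only on a null set.
- The cross-section $U_r(\xi,\eta)$ is real and continuous on $\mathbb R\times I_r$, and $|U_r|\le C(1+|\xi|)^{-3}$.

The associated initial data are
$$u_0^\epsilon(x,y)=\sum_r1_{I_r}(\epsilon y)\,U_r\big(x-\epsilon^{-1}\gamma_r(\epsilon y),\,\epsilon y\big)+e_\epsilon(x,y), \tag{3.1}$$
where $\sup|e_\epsilon|\le C$ and $\epsilon\iint|e_\epsilon|(1+|\epsilon x|)^{1/2}\,dx\,dy\to0$.

The term $e_\epsilon$ allows any fixed bounded, rapidly decaying perturbation, however large. It also allows the ends and joints to be smoothed. Thus smooth ridges with exponentially decaying cross-sections can be made to satisfy Theorem 2.1.

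Fix $(X,Y,T)$ with $T>0$, and put
$$P(\eta)=X+\beta(\eta-Y)^2,\qquad d_r=P-\gamma_r,\qquad w_r=\tfrac12d_r' .$$
The parabola $P$ divides the initial plane into two parts. We say that a ridge is in the *bulk* where $d_r<0$, and in the *void* where $d_r>0$.

The bulk contribution is
$$B=\sum_r\int_{\{d_r<0\}}\sigma\Big(|w_r|+i\sqrt{-\beta d_r}\,;\,U_r(\cdot,\eta)\Big)d\eta .$$

For a finite family $g=(g_1,\dots,g_n)$ of functions, let $N_r(\eta)$ be the number of $j$ with $g_j(\eta)=d_r(\eta)$. Define the reward of the family and the cost of a path by
$$\mathcal R(g)=\sum_r\int_{\{d_r>0\}}\Lambda\big(N_r(\eta);U_r(\cdot,\eta)\big)d\eta,\qquad \mathcal C(g_j)=\int\big(\tfrac14g_j'^2+\beta g_j\big)d\eta .$$
The void contribution is
$$S=\sup\Big\{\mathcal R(g)-\sum_j\mathcal C(g_j):\ n\ge0,\ g_j\in H^1(\mathbb R)\text{ nonnegative with compact support}\Big\}.$$

**Theorem 3.2.** *Let $\tau_\epsilon$ be (2.1) for the data (3.1). At every point $(X,Y,T)$ at which the sets $\{d_r=0\}$ are null,*
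$$\lim_{\epsilon\to0}\epsilon\ln\tau_\epsilon(X/\epsilon,Y/\epsilon,T/\epsilon)=F(X,Y,T):=B+S .$$
*The convergence also holds in $L^1_{\rm loc}(\{T>0\})$. If the data satisfy Theorem 2.1, the solution of (1.1) therefore obeys*
$$\epsilon^{-1}u(X/\epsilon,Y/\epsilon,T/\epsilon)\to2F_{XX}\quad\text{in distributions on }\{T>0\}.$$

For given $(Y,T)$ the null set condition excludes at most countably many $X$. For straight crests it excludes none.

### 3.2. Reduction to separated ridges

For a potential $V(z,s)$ write
$$\langle V\rangle=\sum_j\int V(z_j(s),s)\,ds,\qquad \Phi(V)=\epsilon\ln\mathbb Ee^{\langle V\rangle}.$$
The functional $\Phi$ is convex and increasing, and $|\Phi(V)|\le\Phi(|V|)$. By (2.1), $\epsilon\ln\tau_\epsilon=\Phi(V)$ with
$$V(z,s)=u_0^\epsilon\big(\epsilon^{-1}P(\epsilon s)-z,\,s\big).$$
Reflecting $U_r$ in $\xi$ changes neither $\Lambda$ nor $\sigma$. So we may take the ridges of $V$ to be $U_r(z-\epsilon^{-1}d_r(\epsilon s),\epsilon s)$.

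Let $\varrho(G)=e^{-G}$ for $G\ge0$ and $\varrho(G)=(1-G)^{1/2}$ for $G<0$. Put
$$\|V\|_*=\epsilon\iint|V|\,\varrho(\beta\epsilon z)\,dz\,ds .$$

**Lemma 3.3.** *If $\beta\epsilon\le1$, then $|\Phi(V)|\le Ce^{\|V\|_\infty}\|V\|_*$. If both norms of $V$ and of $V'$ are at most $A$, then for $0<\alpha<1$,*
$$|\Phi(V)-\Phi(V')|\le C_A\alpha+Ce^{4A/\alpha}\|V-V'\|_*. \tag{3.2}$$

*Proof.* We may assume $V\ge0$. Consider first the $N$-fermion process in (A3). Let $\Pi_s$ be the projection onto the $N$ lowest eigenfunctions of $H_N-V(\cdot,s)$. By the variational principle, $V(\cdot,s)$ lowers the ground state energy by at most $\operatorname{Tr}(\Pi_sV)$. The Feynman–Kac formula then gives
$$\ln\mathbb Ee^{\langle V\rangle}\le\int\operatorname{Tr}(\Pi_sV)\,ds .$$

These $N$ eigenvalues are nonpositive, and $c_Nz^2\ge0$. Hence for every $h>0$, with $G=\beta\epsilon z$,
$$\Pi_s(z,z)\le e^{h\|V\|_\infty}e^{-hH}(z,z)=e^{h\|V\|_\infty}(4\pi h)^{-1/2}e^{-hG+(\beta\epsilon)^2h^3/12}.$$
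Take $h=1/(1+\max(-G,0))$. Letting $N\to\infty$ and using Fatou's lemma proves the bound for continuous $V$ with compact support. Monotone approximation extends it to lower semicontinuous $V$, and then to Borel $V$.

For (3.2), put $W=V'-V$. Convexity gives
$$\Phi(V')\le(1-\alpha)\Phi(V)+\tfrac\alpha2\Phi(2|V|)+\tfrac\alpha2\Phi(2|W|/\alpha).$$
Apply the first bound, and then exchange $V$ and $V'$. ∎

For the data (3.1) both norms are bounded, locally uniformly in $(X,Y,T)$. Indeed, $d_r$ grows quadratically, so a measurable set $J\subset I_r$ contributes at most $C\int_J(1+|\eta|)^{-2}d\eta$ to $\|V\|_*$. The term $e_\epsilon$ and the tails $|\xi|>\epsilon^{-1/2}$ contribute $o(1)$.

We call a network *separated* if every $I_r$ is compact and there is $\delta_0>0$ such that $|d_r|\ge\delta_0$ on $I_r$, and $|d_r-d_{r'}|\ge\delta_0$ on $I_r\cap I_{r'}$ for $r\ne r'$.

In Sections 4 and 5 the network is separated, $e_\epsilon=0$, and each $U_r$ is cut off at $|\xi|=\epsilon^{-1/2}$. For small $\epsilon$ the ridges then have disjoint supports, and
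$$V=V_b+V_v,$$
where $V_b$ is supported in $\{\epsilon z\le-\delta_0/2\}$ and $V_v$ in $\{\epsilon z\ge\delta_0/2\}$.

## 4. The ridges in the bulk

**Proposition 4.1.** $\Phi(V_b)\to B$.

*Proof.* **Step 1: a determinant.** Let $A=|V_b|^{1/2}KV_b^{1/2}$. Step 2 shows that $A$ is Hilbert–Schmidt. By (A1), $\mathbb E\langle V_b\rangle^n$ is the integral of an $n\times n$ determinant of $K$ against $V_b^{\otimes n}$. Summing the series and using the Hilbert–Carleman formula [19, Chapter 9], we get
$$\mathbb Ee^{\nu\langle V_b\rangle}=e^{\nu\mathbb E\langle V_b\rangle}\det{}_2(1+\nu A),\qquad\nu\in\mathbb C. \tag{4.1}$$
A factorization of this kind also appears in [10].

**Step 2: the local limit.** The normalized eigenfunctions of $H$ are
$$e_E(z)=(\beta\epsilon)^{-1/6}\operatorname{Ai}\big((\beta\epsilon)^{-2/3}(\beta\epsilon z-E)\big),$$
and they satisfy $|e_E(z)|\le C|E-\beta\epsilon z|^{-1/4}$. Put $\Delta=s-s'$. Inserting this bound in (A1) gives, on the support of $V_b$,
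$$|K|\le C\min(|\Delta|^{-1/2},|\Delta|^{-1}),\qquad\int|K|^2dz'\le C|\Delta|^{-1/2}.$$

Use the coordinate $\xi=z-\epsilon^{-1}d_r(\epsilon s)$ on ridge $r$. Then $A$ acts on $L^2(\mathbb R_s;\bigoplus_rL^2(\mathbb R_\xi))$, and its operator-valued kernel satisfies
$$\|A(s,s-\Delta)\|_2^2\le C\min(|\Delta|^{-1/2},|\Delta|^{-2}). \tag{4.2}$$

Now let $\beta\epsilon z\to G<0$. For $E<G$ we have $e_E(z)\to0$. For $E>G$,
$$e_E(z)=\pi^{-1/2}(E-G)^{-1/4}\sin\Big(\frac{2(E-\beta\epsilon z)^{3/2}}{3\beta\epsilon}+\frac\pi4\Big)+o(1).$$
The Riemann–Lebesgue lemma in $E$ has three consequences.

- For $z-z'$ bounded and $\Delta\ne0$, $K$ tends to the kernel with Fourier symbol $1/(i\omega-\varpi^2-G)$. Here $\varpi$ and $\omega$ are dual to $z-z'$ and $\Delta$.
- The density of lines tends to $\sqrt{-G}/\pi$.
- $K$ tends to zero between different ridges.

On one ridge $z-z'\to\xi-\xi'+2w\Delta$. By (4.2) and dominated convergence, $A(\eta/\epsilon,\eta/\epsilon-\Delta)$ converges in $L^2(d\eta\,d\Delta)$, with values in the Hilbert–Schmidt class.

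The Fourier transform of the limit in $\Delta$ is an operator $\mathsf a(\eta,\omega)$, which is a direct sum over the ridges. Put $G=\beta d_r$, $w=w_r$ and
$$k^2=w^2+G-i\omega,\qquad\operatorname{Re}k\ge0 .$$
The block of ridge $r$ has kernel $-|U_r(\xi)|^{1/2}R(\xi-\xi')U_r^{1/2}(\xi')$, where $R$ has symbol $1/((\varpi+iw)^2+k^2)$. Thus
$$R(\xi)=\begin{cases}e^{w\xi-k|\xi|}/2k,&\operatorname{Re}k>|w|,\\[2pt] -1_{w\xi<0}\,e^{w\xi}\sinh(k|\xi|)/k,&\operatorname{Re}k<|w|.\end{cases}$$

**Step 3: the symbol is invertible.** The first case occurs exactly when $|\omega|>2|w|\sqrt{-G}$, and then $|\operatorname{Im}k|\ge\sqrt{-G}$. The factor $e^{w\xi}$ cancels in each term of the Hilbert–Carleman series. So the block contributes
$$a(k;\nu U_r)\,e^{\nu\bar U_r/2k}$$
to $\det_2(1+\nu\mathsf a)$. For real $\nu$ this is nonzero, also on the boundary of the range, because $k$ is not real. In the second case the block is a Volterra operator and contributes $1$.

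Split each range according to the signs of $w$ and $\omega$. On each piece $R$ is uniformly bounded, and the block extends continuously to the closure in Hilbert–Schmidt norm. It tends to zero as $|\omega|\to\infty$. By compactness, there is a bounded convex neighbourhood $\Omega\subset\mathbb C$ of $[0,2]$ on which $(1+\nu\mathsf a)^{-1}$ is uniformly bounded. Hence
$$b(\nu)=\nu\sum_r\int\frac{\bar U_r\sqrt{-\beta d_r}}\pi\,d\eta+\iint\ln\det{}_2(1+\nu\mathsf a)\,\frac{d\eta\,d\omega}{2\pi}$$
is holomorphic in $\Omega$, with $b(0)=0$.

The two signs of $\omega$ give complex conjugate determinants at $\nu=1$. For $\omega<0$ we have $d|\omega|=-2ik\,dk$, and $k$ runs from $|w|+i\sqrt{-G}$ to infinity. Deforming this path to a horizontal ray gives $\operatorname{Re}b(1)=B$.

**Step 4: an upper bound for complex $\nu$.** Given $\alpha>0$, choose a step function $\tilde{\mathsf a}$ on finitely many rectangles of a grid in $(\eta,\omega)$. We take its nonzero values to be values of $\mathsf a$, and we require
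$$\|\tilde{\mathsf a}-\mathsf a\|_{L^2(d\eta\,d\omega/2\pi)}\le\alpha .$$
On each interval $J/\epsilon$, with $J$ an $\eta$-interval of the grid, let $\tilde A$ be the periodic Fourier multiplier with symbol $\tilde{\mathsf a}$. Then $(1+\nu\tilde A)^{-1}$ is bounded on $\Omega$, uniformly in $\alpha$ and $\epsilon$.

By Riemann sums, the kernel of $\tilde A$, as a function of $(\eta,\Delta)$, converges almost everywhere to the inverse Fourier transform of $\tilde{\mathsf a}$. Its $L^2$ norm converges too, so the convergence holds in $L^2$. With Step 2 this gives
$$\limsup\epsilon\|A-\tilde A\|_2^2\le\alpha^2 .$$
Riemann sums also show that $\epsilon\ln\det_2(1+\nu\tilde A)$ tends to the double integral in $b(\nu)$ with $\tilde{\mathsf a}$ in place of $\mathsf a$. This replacement changes the integral by $O(\alpha)$, since
$$\partial_\nu\ln\det{}_2(1+\nu\mathsf a)=-\nu\operatorname{Tr}\big[\mathsf a^2(1+\nu\mathsf a)^{-1}\big].$$

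With $D=\nu(1+\nu\tilde A)^{-1}(A-\tilde A)$ we have
$$\det{}_2(1+\nu A)=\det{}_2(1+\nu\tilde A)\det{}_2(1+D)\,e^{-\nu\operatorname{Tr}\tilde AD},\qquad|\det{}_2(1+D)|\le e^{\|D\|_2^2/2}.$$
Since $\alpha$ is arbitrary, (4.1) shows that
$$h_\epsilon(\nu):=\epsilon\ln\big|\mathbb Ee^{\nu\langle V_b\rangle}\big|-\operatorname{Re}b(\nu)$$
satisfies $\limsup_{\epsilon\to0}\sup_\Omega h_\epsilon\le0$.

**Step 5: the lower bound.** The functions $h_\epsilon$ are subharmonic and vanish at $0$. Every subsequence has a further subsequence converging in $L^1_{\rm loc}(\Omega)$ to a subharmonic $h\le0$ with $h(0)=0$ [20, Theorem 4.1.9]. The maximum principle gives $h\equiv0$. So there are $\nu_\epsilon\to1$ with $h_\epsilon(\nu_\epsilon)\to0$.

Since $|\mathbb Ee^{\nu\langle V_b\rangle}|\le\mathbb Ee^{\operatorname{Re}\nu\langle V_b\rangle}$, we obtain $\liminf\Phi((\operatorname{Re}\nu_\epsilon)V_b)\ge B$. By (3.2), $\liminf\Phi(V_b)\ge B$. ∎

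## 5. The ridges in the void

**Proposition 5.1.** $\Phi(V_b+V_v)-\Phi(V_b)\to S$.

*Proof.* Let all the intervals $I_r$ lie in $[-R,R]$, and fix $\alpha>0$. We choose parameters in the order $M,L,\delta,n$, and take $\epsilon$ small last.

**Step 1: conditioning.** Put $Z_j(\eta)=\epsilon z_j(\eta/\epsilon)$, and consider the event
$$\mathcal G=\{Z_1\le M\ \text{and}\ |Z_{n+1}|\le\delta\ \text{on }[-L-2,L+2]\}.$$
Apply (A4) on $O(\epsilon^{-1/3})$ unit intervals, with $v$ of order $\epsilon^{-2/3}$. For every $Q$ there is $M$ such that, for all $L,\delta$ and all sufficiently large $n$, we have $\mathbb P(\mathcal G^c)\le e^{-Q/\epsilon}$ for small $\epsilon$.

By Lemma 3.3 and the Cauchy–Schwarz inequality, we can fix $Q$ so that $\mathcal G^c$ contributes a vanishing fraction of both $\mathbb Ee^{\langle V_b\rangle}$ and $\mathbb Ee^{\langle V_b+V_v\rangle}$.

Let $\mathcal F$ be generated by the lines $j>n$ and by the top $n$ lines outside $(-L-2,L+2)$. Work on the event in $\mathcal F$ that $|Z_{n+1}|\le\delta$ on this window and $Z_1\le M$ at its ends. For $\delta<\delta_0/2$, only the top $n$ lines meet $V_v$, and only the other lines meet $V_b$. It therefore suffices to prove
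$$\mathbb E\big[e^{\langle V_v\rangle}1_{\mathcal G}\,\big|\,\mathcal F\big]\le e^{(S+3\alpha)/\epsilon},\qquad\mathbb E\big[e^{\langle V_v\rangle}\,\big|\,\mathcal F\big]\ge e^{(S-3\alpha)/\epsilon}\,\mathbb P(\mathcal G\,|\,\mathcal F). \tag{5.1}$$
All estimates below are uniform in the conditioning.

Let $\eta_\pm$ be the first maximizer of $Z_{n+1}(\eta)-(\eta\mp L)^2$ in the window. For $\delta\le\frac12$ we have $|\eta_\pm\mp L|\le1$, and
$$Z_{n+1}(\eta)\le Z_{n+1}(\eta_\pm)+C_L|\eta-\eta_\pm|. \tag{5.2}$$

Let $\mathbf b$ denote the values of $Z_1,\dots,Z_n$ at $\eta_\pm$. Call a family of paths *admissible* if it is ordered and lies above line $n+1$. Let $\mathcal Z_W(\mathbf b)$ be the total weight in (A2) of the admissible paths on $[\eta_-,\eta_+]$ with these end values, including an extra factor $e^{\langle W\rangle}$.

The conditional density of $\mathbf b$ is proportional to $\pi(\mathbf b)\mathcal Z_0(\mathbf b)$, where $\pi$ is the weight of the two outer pieces. Let $v=(n,n-1,\dots,1)$, and let $\mathbf b^*$ be $\mathbf b$ with $\epsilon v$ added at both ends. Adding a linear ramp to the outer pieces preserves admissibility and changes their weight by a bounded factor. Hence, with $c>0$ independent of $\epsilon$,
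$$\pi(\mathbf b^*)\ge c\,\pi(\mathbf b)\qquad\text{when }\max\mathbf b\le M. \tag{5.3}$$

**Step 2: centring.** Let $m_j$ be the least function on $[\eta_-,\eta_+]$ that lies above $Z_{n+1}$, has the $j$th end values in $\mathbf b$, and makes $m_j-\beta\eta^2$ concave. It has the following properties.

- $m_1\ge\dots\ge m_n\ge Z_{n+1}$.
- $\mu_j=\beta-\frac12m_j''$ is a nonnegative measure supported on $\{m_j=Z_{n+1}\}$.
- By (5.2), $m_j'$ and the mass of $\mu_j$ are bounded in terms of $L$ and $M$.
- For large $L$, we have $|m_j|\le\delta$ and $|m_j'|\le C\sqrt\delta$ on $[-L/2,L/2]$.

For the last property, compare $m_j$ with $\delta+\beta\sum_\pm(\sqrt{M/\beta}-|\eta-\eta_\pm|)_+^2$ to get $|m_j|\le\delta$ away from the ends. Then use $m_j''\le2\beta$.

Write $z_j(s)=\epsilon^{-1}m_j(\epsilon s)+\Xi_j(s)$, and let $\widehat{\mathcal Z}_W$ be $\mathcal Z_W$ multiplied by $\exp(\epsilon^{-1}\sum_j\mathcal C(m_j))$. By the Cameron–Martin formula, $\widehat{\mathcal Z}_W(\mathbf b)$ is the integral of
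$$\exp\Big(\langle W\rangle-\sum_j\int\Xi_j(\eta/\epsilon)\,\mu_j(d\eta)\Big)1_{\rm admissible} \tag{5.4}$$
against the unnormalized Wiener measure of paths $\Xi$ from $0$ to $0$. With the same $m_j$, the same holds for $\mathbf b^*$ up to a bounded factor, with paths from $v$ to $v$. The total mass of this Wiener measure is of order $\epsilon^{n/2}$.

We shall prove that, for $\max\mathbf b\le M$,
$$\widehat{\mathcal Z}_0(\mathbf b)\le1,\qquad\widehat{\mathcal Z}_{V_v}(\mathbf b)\le e^{(S+\alpha)/\epsilon}, \tag{5.5}$$
$$\widehat{\mathcal Z}_0(\mathbf b^*)\ge e^{-\alpha/\epsilon},\qquad\widehat{\mathcal Z}_{V_v}(\mathbf b^*)\ge e^{(S-\alpha)/\epsilon}. \tag{5.6}$$
These give
$$\mathcal Z_{V_v}(\mathbf b)\le e^{(S+2\alpha)/\epsilon}\mathcal Z_0(\mathbf b^*),\qquad\mathcal Z_{V_v}(\mathbf b^*)\ge e^{(S-\alpha)/\epsilon}\mathcal Z_0(\mathbf b).$$
Integrating against $\pi(\mathbf b)$ and using (5.3) yields (5.1).

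**Step 3: proof of (5.5).** Admissible paths have $\Xi_j\ge0$ on the support of $\mu_j$. This proves the first bound, and it lets us replace $\Xi_j$ by its positive part in (5.4).

For the second bound it is enough to consider sequences $\epsilon\to0$ along which $\eta_\pm$ converge, $m_j$ converges uniformly and $\mu_j$ converges weakly. We keep the same letters for the limits. Put
$$\mathcal E_j(f)=\tfrac14\int f'^2\,d\eta+\int f_+\,d\mu_j .$$
We claim that
$$\limsup\epsilon\ln\widehat{\mathcal Z}_{V_v}(\mathbf b)\le\sup_{f_j\in H_0^1(\eta_-,\eta_+)}\Big\{\mathcal R(m+f)-\sum_j\mathcal E_j(f_j)\Big\}. \tag{5.7}$$

We have $\langle V_v\rangle=O(1/\epsilon)$. By Schilder's theorem and exponential tightness, it suffices to estimate the contribution of a tube $|\epsilon\Xi(\cdot/\epsilon)-f|<\rho$, with $f_j\in H^1_0$ and $g=m+f$ ordered.

In the tube, ridge $r$ acts only on the indices in
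$$\mathcal J_r(\eta)=\{j:|g_j(\eta)-d_r(\eta)|\le3\rho\}.$$
For small $\rho$ these are disjoint blocks of consecutive indices. For test functions $\varphi_j\in C_c^\infty(\eta_-,\eta_+)$ we also have, in the tube,
$$\epsilon\sum_j\int\varphi_j(\epsilon s)\,d\Xi_j=\sum_j\int\varphi_jf_j'\,d\eta+O(\rho).$$

Insert the factor $\exp\sum_j\int\varphi_j\,d\Xi_j$, and drop all constraints except $z_1>\dots>z_n$. The resulting weight is the Dirichlet heat kernel in this chamber for the generator
$$\sum_j\big(\partial_j^2+(2\varphi_j+m_j')\partial_j+\varphi_j^2\big)+\sum_r\sum_{j\in\mathcal J_r}U_r(z_j-\epsilon^{-1}d_r).$$
The first-order terms are antisymmetric. Extending a function antisymmetrically within each block shows that the quadratic form is at most
$$\sum_j\varphi_j^2+\sum_r\Lambda(|\mathcal J_r|;U_r)+o(1).$$
The energy estimate bounds the $L^2$ propagator accordingly. One unit of time at each end converts this into a bound on the kernel.

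Finally, the $\mu_j$ term in (5.4) contributes $-\sum_j\int(f_j)_+d\mu_j+O(\rho)$. Let $\rho\to0$, so that $|\mathcal J_r|\downarrow N_r$, and then let $\varphi_j\to f_j'/2$ in $L^2$. This proves (5.7).

It remains to show that the supremum in (5.7) is less than $S+\alpha$. We may assume that $f_j\ge0$ and that the expression in braces is nonnegative. Then $\sum_j\mathcal E_j(f_j)\le\sup\mathcal R$, which is finite by the Lieb–Thirring inequality.

Discard each $j$ for which $m_j+f_j$ meets no crest. Every remaining $f_j$ reaches $\delta_0/2$, so $\mathcal E_j\ge c\,\delta_0^2/L$. The number of remaining paths is therefore bounded independently of $\delta$ and $n$. Integration by parts gives
$$\beta\int_{-L/2}^{L/2}f_j\,d\eta\le\int f_j\,d\mu_j+O_L(\sqrt\delta).$$
For small $\delta$ it follows that $\sum_j\|f_j\|^2_{L^2(-L/2,L/2)}\le C$, with $C$ independent of $L$.

Let $\chi$ equal $1$ on $[-R,R]$ and $0$ outside $[-L/2,L/2]$, and be linear in between. The paths $\tilde g_j=\chi\,(m_j+f_j)_+$ are competitors for $S$ with the same reward, and
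$$\sum_j\mathcal C(\tilde g_j)\le\sum_j\mathcal E_j(f_j)+C/L+O_L(\sqrt\delta).$$
Taking $L$ large and then $\delta$ small proves (5.5).

**Step 4: proof of (5.6).** Choose $g_1,\dots,g_k$ whose value is within $\alpha/2$ of $S$. Sorting them pointwise changes neither the reward nor the total cost, so we assume $g_1\ge\dots\ge g_k$. Take $L$ so large that their supports lie in $(-L/2,L/2)$. Take $n\ge k$, and put $g_j=0$ for $j>k$.

For a large constant $\nu$ define
$$\hat g_j=(1-g_j/\delta_0)_+\,m_j+(1-\epsilon\nu)g_j,\qquad f_j=\hat g_j-m_j .$$
This expression increases with both $g_j$ and $m_j$. Hence $\hat g_1\ge\dots\ge\hat g_n\ge Z_{n+1}$. Moreover $f_j=0$ for $j>k$, and
$$\sum_j\mathcal E_j(f_j)=\sum_j\mathcal C(g_j)+O(\sqrt\delta)+o(1),$$
with a constant independent of $n$.

Let $D$ be a bounded smooth domain in $\{\Xi_1>\dots>\Xi_n>0\}$ that contains $v$. Restrict the integral to the paths $z_j=\epsilon^{-1}\hat g_j+\Xi_j$ with $\Xi$ staying in $D$. All of them are admissible. The additional shift by $f$ produces the factor
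$$\exp\Big(-\epsilon^{-1}\sum_j\mathcal E_j(f_j)-\tfrac12\sum_j\int f_j'(\epsilon s)\,d\Xi_j+O(1)\Big).$$

The stochastic integral is negligible. Indeed, the $f_j$ range over a precompact subset of $H^1$, so they can be approximated arbitrarily well by finitely many smooth functions. For a smooth function the integral is $O(1)$, since $\Xi$ is bounded. For a remainder of $H^1$ norm $\rho$, the integral exceeds $\alpha/(10k\epsilon)$ with bridge probability at most $2\exp(-c_k\alpha^2/\rho^2\epsilon)$. For small $\rho$ this is negligible beside all the other factors, which are $e^{O(1/\epsilon)}$.

The potential felt by $\Xi$ converges in $L^1(d\eta;C(\bar D))$ to
$$\mathcal V(\Xi,\eta)=\sum_{j,r}1_{\{g_j(\eta)=d_r(\eta)\}}\,U_r(\Xi_j-\nu g_j(\eta),\eta).$$
Let $E_D(\eta)$ be the top Dirichlet eigenvalue of $\Delta_\Xi+\mathcal V(\cdot,\eta)$ in $D$. The Feynman–Kac weight of the paths in $D$ is
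$$\exp\Big(\epsilon^{-1}\Big(\int E_D\,d\eta+o(1)\Big)\Big).$$
If $\mathcal V$ is a step function of $\eta$, this follows from the positivity of the principal eigenfunctions. The general case follows because both exponents are Lipschitz in the norm of $L^1(d\eta;C(\bar D))$.

Let $D$ exhaust the chamber, and then let $\nu\to\infty$. For fixed $\eta$, group the indices according to the value of $g_j(\eta)$. As a trial function take a product, over the groups, of Slater determinants of compactly supported functions located near $\nu g_j$. For a group on ridge $r$, use nearly optimal functions for $\Lambda(N_r;U_r)$. For the other groups, use widely spread functions. For large $\nu$ the supports are disjoint and correctly ordered, so
$$\liminf E_D(\eta)\ge\sum_r\Lambda(N_r(\eta);U_r).$$
Fatou's lemma gives the second bound in (5.6). The first is the case $k=0$, $V_v=0$. ∎

*Proof of Theorem 3.2.* Exhaust the intervals $I_r$, up to null sets, by increasing finite unions of compact intervals that form separated networks. For each such network, Propositions 4.1 and 5.1 give the limit $B+S$.

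By (3.2), the error made in $\Phi$ tends to zero along the exhaustion, uniformly as $\epsilon\to0$. The values of $S$ increase to the full value by monotone convergence.

The values of $B$ converge too. The sets $\{d_r<0\}$ are bounded. The integrand $\sigma$ is also bounded, because Lemma 3.3 and Proposition 4.1 give $|\int_J\sigma\,d\eta|\le C|J|$ for every compact interval $J$ in the bulk.

Finally, Lemma 3.3 and dominated convergence give the convergence in $L^1_{\rm loc}$. ∎

## 6. The initial value problems with half-soliton data

### 6.1. The limit in closed form

Let $u_0$ be a sum of finitely many half-solitons $[q_r,p_r]$ issuing from the origin, plus a fixed bounded, rapidly decaying term. The *upper* half-solitons occupy $y>0$, and the *lower* ones occupy $y<0$. We assume only that two half-solitons on the same side have different slopes. The data do not depend on $\epsilon$, so the limit $\epsilon\to0$ is the long-time limit.

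Put
$$\theta(\kappa)=\kappa X+\kappa^2Y-\kappa^3T,\qquad\kappa_\pm=\frac{Y\pm\sqrt{Y^2+3XT}}{3T},$$
so that $\kappa_\pm$ are the critical points of $\theta$. Let $[\kappa]_r$ be the point of $[q_r,p_r]$ nearest to $\kappa$, and define
$$\psi_r(\kappa)=\begin{cases}\big(\theta(q_r)-\theta([\kappa]_r)\big)_+,& r\text{ upper},\\[2pt]\big(\theta([\kappa]_r)-\theta(p_r)\big)_+,& r\text{ lower}.\end{cases}$$

**Theorem 6.1.** *If $Y^2+3XT\ge0$, then*
$$F=\min_{\kappa_-\le\kappa\le\kappa_+}\ \sum_r\psi_r(\kappa). \tag{6.1}$$
*If $Y^2+3XT<0$, take $\operatorname{Im}\kappa_+>0$. Let $\phi_r=\arg(\kappa-\kappa_-)$ for upper $r$, and $\phi_r=\pi-\arg(\kappa-\kappa_-)$ for lower $r$. Then*
$$F=\frac1\pi\sum_r\int_{q_r}^{p_r}|\theta'(\kappa)|\,(\phi_r-\sin\phi_r\cos\phi_r)\,d\kappa. \tag{6.2}$$
*In this region the weak limit of $\epsilon^{-1}u$ is the diffracted wave*
$$2F_{XX}=\frac1{\pi\sqrt{-Y^2-3XT}}\Big(\sum_{\rm upper}-\sum_{\rm lower}\Big)\ln\Big|\frac{p_r-\kappa_+}{q_r-\kappa_+}\Big|. \tag{6.3}$$

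*Proof.* **Step 1: calibrations.** In this proof $(x,\eta)$ are slow coordinates on the initial plane, so the void is $x\le P(\eta)$. Put
$$\Theta(\kappa)=\theta(\kappa)-\kappa x-\kappa^2\eta,\qquad s=\beta(Y-\eta),\qquad k_\pm=s\pm\sqrt{\beta(P-x)} .$$
The $k_\pm$ are the critical points of $\Theta$, and they equal $\kappa_\pm$ at the origin. The functions $h_\pm=-\Theta(k_\pm)$ satisfy $h_+\le h_-$ and $\nabla h_\pm=(k_\pm,k_\pm^2)$. They agree on the parabola.

Call $h$ a *calibration* if:

- it is locally Lipschitz on the upper and lower halves of the void;
- it equals $h_\pm$ on the parabola;
- $h_\eta\ge h_x^2$ almost everywhere;
- it does not jump down as $\eta$ crosses $0$.

Along the parabola $dh_\pm/d\eta=-P'^2/4$. So a path $x=P-g$ has cost
$$\mathcal C(g)=\int\Big(\tfrac14\dot x^2+\frac{dh}{d\eta}\Big)d\eta+(\text{jump of }h\text{ at }\eta=0). \tag{6.4}$$
The integrand is nonnegative almost everywhere. To see this, mollify $h$ and use $\frac14\dot x^2+k\dot x+k^2\ge0$. Since $\dot x=-2c_r$ on crest $r$, it follows that
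$$S\le\sum_r\int_{\{d_r>0\}}\Big(\lambda_r^2-c_r^2-\frac{dh}{d\eta}\Big)_+d\eta, \tag{6.5}$$
where $h$ is differentiated along the crest.

Each point of the void is reached from the parabola by a tangent segment of slope $-2k_+$. On it the integrand of (6.4) vanishes for $h=h_+$. Likewise, the tangent segment of slope $-2k_-$ leads back to the parabola, and on it the integrand vanishes for $h=h_-$.

The symmetry $(\eta,Y,\kappa,h)\mapsto(-\eta,-Y,-\kappa,-h)$ exchanges upper and lower rays. So we compute only on upper rays.

**Step 2: one ray.** On the ray $x=-2c\eta$ we have $\Theta(\kappa)=\theta(\kappa)-\eta(\kappa-c)^2+c^2\eta$, and
$$w=c-s,\qquad\dot w=\beta,\qquad k_\pm=c-w\pm\sqrt{w^2+D},\qquad D=\beta\theta'(c).$$

Suppose that $k(\eta)$ is piecewise either constant or one of $k_\pm$. In the void put $O(\eta)=\Theta(q)-\Theta([k])$. Then
$$\dot O=-\big(\lambda^2-(k-c)^2\big)_+ .$$

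In the bulk put $\varkappa=\sqrt{-w^2-D}$ and $\phi=\arg(\kappa-s+i\varkappa)$, and define
$$O(\eta)=\frac1{\pi\beta}\int_q^p\Big[\big((\kappa-s)^2+\varkappa^2\big)\phi-(\kappa-s)\varkappa\Big]d\kappa .$$
We have $\dot s=-\beta$ and $\varkappa\dot\varkappa=-\beta w$. So the bracket has derivative $2\beta[(\kappa-c)\phi-\varkappa]$, and (2.3) gives $\dot O=-\sigma$.

The two definitions agree on the parabola when $k=k_\pm$ there. If $k=k_-$ for large $\eta$, then $O$ eventually vanishes. Hence, when $O$ is continuous, the *total* of the ray satisfies
$$\int_{\rm bulk}\sigma\,d\eta+\int_{\rm void}\big(\lambda^2-(k-c)^2\big)_+d\eta=O(0). \tag{6.6}$$

**Step 3: the case $Y^2+3XT\le0$.** Take the calibration $h=h_-$ for $\eta>0$ and $h=h_+$ for $\eta<0$. By (6.5) and (6.6), $F$ is at most the sum of the totals.

This bound is attained. On each upper ray, start a path where the ray leaves the bulk, follow the ray while $k_->q$, and return along the tangent. The sum of the totals is (6.2) when $Y^2+3XT<0$, and (6.1) when $Y^2+3XT=0$.

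Differentiating (6.2) gives $F_X=-\pi^{-1}\sum_r\int\phi_r\,d\kappa$. A second differentiation gives (6.3).

**Step 4: the upper bound for $Y^2+3XT>0$.** For $\kappa\in[\kappa_-,\kappa_+]$ let $\check\kappa$ be the smallest root of $\theta(\cdot)=\theta(\kappa)$. As $\kappa$ increases, $\check\kappa$ decreases. The midpoint $(\kappa+\check\kappa)/2$ increases from $\kappa_-$, because the three roots have sum $Y/T$ and the largest root decreases.

Fix $\kappa_*\in[\kappa_-,\kappa_+]$ and put $c_*=(\kappa_*+\check\kappa_*)/2$. For $c<c_*$ put $l=\sqrt{3D_+}$. If $l>0$, then $c\pm l$ is the pair of roots with midpoint $c$, and $c+l<\kappa_*$.

In the upper half of the void set $c=-x/2\eta$ and $h=-\Theta(k)$, where
$$k=\begin{cases}\min(\check\kappa_*,k_-),&c\ge c_*,\\ \text{the point of }[k_-,k_+]\text{ nearest to }\kappa_*,&c<c_*,\ w\le-l/3,\\ c-l,&c<c_*,\ |w|<l/3,\\ k_-,&c<c_*,\ w\ge l/3.\end{cases}$$
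For $l>0$ we have $k_+=c+l$ at $w=-l/3$ and $k_-=c-l$ at $w=l/3$. Also $\Theta(c+l)=\Theta(c-l)$ on the ray. These identities show that $h$ is continuous.

Outside the third region $\nabla h=(k,k^2)$. Inside it, write $b=c+l$ and differentiate $h=-\Theta(b)=-\Theta(\check b)$:
$$\nabla h=(b,b^2)-\Theta'(b)\nabla b=(\check b,\check b^2)-\Theta'(\check b)\frac{d\check b}{db}\nabla b .$$
Here $\check b<k_-$ and $b>k_+$, so $\Theta'(b)$ and $\Theta'(\check b)$ are negative. Since $d\check b/db<0$, the two coefficients of $\nabla b$ have opposite signs. Thus $\nabla h$ is a convex combination of $(b,b^2)$ and $(\check b,\check b^2)$, and $h_\eta\ge h_x^2$.

Define $h$ for $\eta<0$ by symmetry, with the same $\kappa_*$. At $\eta=0$ the two definitions agree for $x\ge0$. For $x<0$, let $\hat\kappa_*$ be the largest root of $\theta(\cdot)=\theta(\kappa_*)$. Then
$$h(x,0+)\ge\check\kappa_*x-\theta(\kappa_*)\ge\hat\kappa_*x-\theta(\kappa_*)\ge h(x,0-).$$
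So $h$ is a calibration. Along each ray, $c^2+dh/d\eta=(k-c)^2$.

We check that the total of an upper ray is $\psi_r(\kappa_*)$.

- If $c<c_*$ and $l\le\lambda$, then $O$ is continuous. The total is $\theta(q)-\theta([\kappa_*])$, which is therefore nonnegative.
- If $c<c_*$ and $l>\lambda$, then $|k-c|>\lambda$ throughout, and the total is zero. Also $[\kappa_*]=p$ and $\theta(q)<\theta(p)$, so $\psi_r(\kappa_*)=0$.
- If $c\ge c_*$ and $q<\check\kappa_*$, then $p>\kappa_*$, and the total is $\theta(q)-\theta(\kappa_*)$.
- If $c\ge c_*$ and $q\ge\check\kappa_*$, the total is zero, and we need $\theta(q)\le\theta([\kappa_*])$. This is clear for $q\ge\kappa_-$. Otherwise $q=\check\kappa$ for some $\kappa\le\kappa_*$. That pair has midpoint at most $c$, so $\kappa\le p$, and the inequality follows.

By (6.5), $F\le\sum_r\psi_r(\kappa_*)$.

**Step 5: the lower bound.** Call a component of $\{|k-c|<\lambda\}$ on the void part of a ray a *ride*. On an upper ray, $|k-c|$ is continuous. It can decrease only where $k=k_+$, and increase only where $k=k_-$. So each ride ends where $h=h_-$, and it begins at the origin or where $h=h_+$.

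Attach the tangent segments of Step 1 to a ride that begins where $h=h_+$. The reward minus the cost of this path is $\int(\lambda^2-(k-c)^2)\,d\eta$ over the ride.

For $\kappa_*=\kappa_+$ we have $h=h_+$ at the origin too. Hence an upper ray $r$ alone yields $\psi_r(\kappa_+)$, including its bulk part. By symmetry, a lower ray $r'$ alone yields $\psi_{r'}(\kappa_-)$.

We can instead use $\kappa_*=\kappa_-$ on $r$ and $\kappa_*=\kappa_+$ on $r'$, and join the two rays by one path through the origin. Paying for the jump of $h$ there, the pair yields
$$\psi_r(\kappa_-)+\psi_{r'}(\kappa_+)-\theta(\kappa_+)+\theta(\kappa_-). \tag{6.7}$$

On $[\kappa_-,\kappa_+]$ use the increasing variable $\vartheta=\theta(\kappa)$. From the definitions, there are constants $\vartheta_r,\vartheta_{r'}$ in its range such that
$$\psi_r=\psi_r(\kappa_+)+(\vartheta_r-\vartheta)_+,\qquad\psi_{r'}=\psi_{r'}(\kappa_-)+(\vartheta-\vartheta_{r'})_+ .$$
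So joining $r$ to $r'$ gains $\vartheta_r-\vartheta_{r'}$.

Join the largest $\vartheta_r$ to the smallest $\vartheta_{r'}$, and continue while the gain is positive. There is then a value $\vartheta$ that lies above all unjoined upper and all joined lower constants, and below all the other constants. At this value the total yield equals $\sum_r\psi_r$. This proves (6.1). ∎

### 6.2. Comparison with the $\kappa$-system

**Example 6.2.** For one upper half-soliton, (6.1) reads
$$F=\big(\theta(q)-\theta([\kappa_+])\big)_+ .$$
For $Y>(q+2p)T$ its corner line is the crest of the $[q,p]$-soliton. For $3qT<Y<(q+2p)T$ the corner line is $\theta(q)=\theta(\kappa_+)$. There $\kappa_+$ is a double root of $\theta(\cdot)=\theta(q)$, so
$$\kappa_+=\frac{Y-qT}{2T},\qquad X=-\frac{(Y+qT)^2}{4T}+q^2T .$$
These are the rarefaction wave and the parabolic soliton of [1, Section 4].

**Example 6.3.** For V-shaped data and $Y^2+3XT\ge0$, $F$ is the larger of $\psi_r(\kappa_+)+\psi_{r'}(\kappa_-)$ and (6.7). This one formula applies to all the cases (a)–(j) of [1], and to the borderline $\kappa_2=\kappa_3$ that is left out there.

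In case (f) we have $\kappa_1<\kappa_2<\kappa_3<\kappa_4$, with upper soliton $[\kappa_1,\kappa_3]$ and lower soliton $[\kappa_2,\kappa_4]$. Write $\theta_i=\theta(\kappa_i)$. In the region $\kappa_1<\kappa_-<\kappa_3$, $\kappa_2<\kappa_+<\kappa_4$, the formula reduces to
$$F=\max\{0,\ \theta_1-\theta_3,\ \theta_2-\theta_4,\ \theta_1-\theta_4\}.$$
The corner lines are the two incident solitons, the reflected solitons $[\kappa_3,\kappa_4]$ and $[\kappa_1,\kappa_2]$, and the Mach stem $[\kappa_1,\kappa_4]$. The stem occupies
$$(\kappa_1+\kappa_2+\kappa_4)T<Y<(\kappa_1+\kappa_3+\kappa_4)T .$$
The solitons that are added in [1] to regularize the two shocks are thus produced by the KP equation itself.

### 6.3. Summary

Theorem 3.2 gives the slow-scale limit of the KP equation for every ridge network and all positive times. No rule at shocks is imposed, since the supremum defining $S$ selects the resonances. Theorem 6.1 solves the problem explicitly for any number of half-solitons, and (6.3) gives the wave behind them. The local profiles, the phase shifts and the transition near $Y^2+3XT=0$ depend on lower-order terms of $\ln\tau$, which we have not treated.
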